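\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\slp}{\mathfrak{sl}_p}

\title{Ergodicity for deterministic quantum lattice dynamics with conserved charges.}
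\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We construct, in every dimension, translation invariant unitary dynamics in discrete time which have strictly finite range and conserve a prescribed algebra of charges. We show that their translation invariant stationary states are exactly the mixtures of Gibbs states. Thus the Boltzmann ergodic hypothesis holds for these systems, without noise or disorder and with no regularity assumption on the state. As a consequence the one-block estimate is valid in operator norm, and every translation invariant eigenstate on a large torus is in local equilibrium.
\\

\noindent{Keywords: Boltzmann ergodic hypothesis, quantum circuits, conservation laws, Kramers--Wannier duality, local equilibrium.}
\end{abstract}

\tableofcontents

\section{Introduction}

\noindent We consider quantum spin systems on $\Z^d$ which evolve by iteration of a fixed, translation invariant circuit of local unitary gates,
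\[
A\mapsto\alpha^t(A),\qquad t\in\Z .
\]
Our interest is in the case when every gate commutes with the total charges $\sum_xQ_x$, where $Q$ runs through a unital $*$-subalgebra $\Q$ of the matrix algebra $M_q(\C)$. The diagonal $2\times2$ matrices describe conservation of particle number, and $\Q=M_2(\C)$ describes conservation of the total $SU(2)$ spin. The sites may also carry uncharged degrees of freedom, whose tracial state we denote by $\tau$. Such a dynamics preserves the Gibbs states
\begin{equation}\label{gibbs}
\omega_\varrho=\tau\otimes\bigotimes_{x\in\Z^d}\varrho,\qquad \varrho\in\Q,\quad\varrho\geq0,\quad\tr\varrho=1 .
\end{equation}
Here $\varrho$ is of the form $e^{-Q}/\tr\, e^{-Q}$ or is a limit of such matrices. The \emph{Boltzmann ergodic hypothesis} is the converse statement: every state invariant under space and time translations has the form
\begin{equation}\label{hyp}
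\omega=\int\omega_\varrho\,\pi(d\varrho).
\end{equation}

A statement of this type is the dynamical input in the derivation of hydrodynamic equations. For classical Hamiltonian systems it has been obtained after adding a conservative noise \cite{OVY, FFL}, or within a class of states assumed in advance to be Gibbsian \cite{GS}. In the derivation of the Euler equations from quantum dynamics \cite{NY} it is a hypothesis. The structural theory of approach to equilibrium for quantum spins \cite{JPT, JPS} likewise leaves open, as a model dependent question, whether the limiting states have any thermodynamic description. Proofs that there are no further local conserved quantities, such as \cite{Sh}, do not answer it, since a stationary state need not come from a local potential.

The closest rigorous results that we know of for translation invariant circuits concern relaxation to infinite temperature from particular initial states. These include solvable states of dual-unitary circuits \cite{BKP, PBCP}, and Clifford cellular automata \cite{GUWZ, KR}, for which a large class of initial states has recently been treated in all dimensions \cite{FK}. A statement about all eigenstates, again at infinite temperature, is proved in \cite{Ts} for certain inhomogeneous Clifford circuits. For circuits with a conserved charge, the standard tractable models have gates drawn at random at every step \cite{KVH, RPK}.

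For every $d$ and every $\Q$ we give an explicit circuit of finite depth, with a finite dimensional space at each site, for which \eqref{hyp} holds. To our knowledge this was not known for any deterministic quantum dynamics of finite range with a conserved charge. The result, Theorem \ref{main}, is in fact more general. Given any finite list of local moves, we build a deterministic circuit whose translation invariant stationary states are those preserved by each move separately, just as if the moves were applied at random. There can be no analogue for classical reversible cellular automata, which always have periodic orbits. We stress that time is discrete, so that energy is not among the conserved quantities, and that the circuits are specially designed and have a large local dimension.

The source of randomness is a family of auxiliary chains, along which we repeatedly run the sequential circuit for Kramers--Wannier duality (see for example \cite{Ch}). Each run treats a chain according to whether or not its $\Z_p$ symmetry is broken. If it is broken, the outgoing chain has a disorder parameter and is therefore symmetric. This is a form of the exclusion between order and disorder, for which we refer to \cite{KC, Le}. Between two runs we apply weak gates, chosen so that the incoming and outgoing symmetries generate a large Lie algebra. As a result order, if present at all, spreads to all the chains, and this is ruled out by an entropy balance. What remains is a state with both symmetries, and it has to be tracial on the auxiliary chains. Two further known devices are used: non-commuting translates force expectations to vanish \cite{NT}, and a conditional expectation of finite index satisfies the Pimsner--Popa inequality \cite{PP}.

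The paper is arranged as follows. Section 2 defines the system. In Section 3 we describe it on slanted slices of space-time, on which the duality acts exactly. Sections 4, 5 and 6 supply the three tools: order and disorder, the Lie algebra, and the entropy balance. In Section 7 we identify a stationary state on one slice, and in Section 8 we prove that one slice determines it, which gives the main theorem. The last section contains the application to local equilibrium.

\section{The system}

\paragraph{\textit{The Lattice:}}
Fix $d\geq1$ and write the sites of $\Z^d$ as $x=(n,y)$ with $n\in\Z$, $y\in\Z^{d-1}$. The sites with given $n$ form the \emph{plane} $n$. We order $\Z^{d-1}$ lexicographically; for $d=1$ it is a single point.

\paragraph{\textit{The Spins:}}
Each site carries a spin $\C^q$. We are given self-adjoint operators $h_1,\dots,h_m$ of norm at most one, the \emph{moves}, acting on the spins in the cube $|x|_\infty\leq r$, where $r\geq1$. Their translates are denoted by $h_{\nu,x}$.

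\begin{example}\label{ex}
Given $\Q$, take as moves a self-adjoint spanning set of the commutant $\Q'$ at the origin, together with the swaps of the spin at the origin with each of its neighbours. All of these commute with $\sum_xQ_x$ for $Q\in\Q$.
\end{example}

\paragraph{\textit{The Auxiliary Qudits:}}
The elements $c$ of $\Z_{d+4}$ are called \emph{colours}. Choose distinct primes $p_c>\max(6,q,m)$. For each $c$ and $y\in\Z^{d-1}$ the \emph{row} $(c,y)$ is a chain of qudits $\C^{p_c}$ indexed by $i\in\Z$, of which $8n,\dots,8n+7$ are located at the site $(n,y)$. Within a given row we write $p=p_c$, $\zeta=e^{2\pi\ii/p}$, and let $X_i,Z_i$ act on the qudit $i$ by
\[
X|z\rangle=|z+1\rangle,\qquad Z|z\rangle=\zeta^z|z\rangle,\qquad z\in\Z_p .
\]

Let $s_1,\dots,s_{d-1}$ be the standard basis of $\Z^{d-1}$, and put $s_c=0$ for the other colours. We draw two links from every row,
\begin{equation}\label{links}
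(c,y)\to(c+1,y),\qquad (c,y)\to(c+2,y+s_c).
\end{equation}
Since $d+4\geq5$, two given colours are joined in at most one of these ways and in only one direction. A link of the first kind uses as \emph{targets} the qudits $i\equiv0,1\pmod 8$ of its initial row, and as \emph{controls} the qudits $i\equiv4,5$ of its final row. A link of the second kind uses $i\equiv2,3$ and $i\equiv6,7$ respectively. The targets and controls of a link form a \emph{ladder}, and every qudit lies in exactly one ladder. In a ladder we number the targets by $u\in\Z$, with $2n$ and $2n+1$ in the plane $n$, and likewise the controls.

\paragraph{\textit{The States:}}
Let $\A$ be the quasi-local $C^*$-algebra of spins and qudits, $\A_\loc$ its local part, and $\tau$ the tracial state of the qudits. We write $\chi\beta$ for the composition of a state $\chi$ with a map $\beta$. The \emph{centraliser} of $\chi$ is the $C^*$-subalgebra
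\[
\mathcal C(\chi)=\{A\in\A:\chi(AB)=\chi(BA)\text{ for all }B\in\A\}.
\]
A unitary lies in $\mathcal C(\chi)$ exactly when conjugation by it preserves $\chi$. All operators on a set of qudits lie in $\mathcal C(\chi)$ exactly when $\chi$ is the product of the trace on this set and a state on the rest.

\begin{defin}
A state is \emph{balanced} if its centraliser contains all qudit operators and all moves $h_{\nu,x}$. Equivalently, it equals $\tau\otimes\sigma$, where the spin state $\sigma$ is invariant under every $e^{\ii th_{\nu,x}}$.
\end{defin}

\paragraph{\textit{The Gates:}}
Let $0<\varepsilon\leq\varepsilon_0$. The constant $\varepsilon_0\leq1$ depends only on $d,q,r$ and the primes, and is fixed in Section 6. There are three kinds of gates.

The \emph{duality gate} on the qudits $i,i+1$ of a row is
\[
K_i|z,z'\rangle=p^{-1/2}\sum_{w\in\Z_p}\zeta^{w(z-z')}|w,z'\rangle .
\]
The map $A\mapsto K_i^*AK_i$ acts by
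\begin{equation}\label{K}
Z_i\mapsto X_i,\qquad X_i\mapsto Z_i^{-1}Z_{i+1},\qquad Z_{i+1}\mapsto Z_{i+1},\qquad X_{i+1}\mapsto X_iX_{i+1}.
\end{equation}

On a target put $P^k=|k\rangle\langle k|$ and $S^k=|k+1\rangle\langle k+2|+|k+2\rangle\langle k+1|$, and on a control put $\Pi^l=|l\rangle\langle l|$. The \emph{ladder gates} are
\begin{equation}\label{R}
R_u=\exp\Big(-\ii\,\Pi^0_u\otimes\big(\theta_{1,u}P^0_u+\theta_{2,u}S^0_u+\theta_{3,u}P^0_uP^0_{u+1}\big)\Big).
\end{equation}
The angles depend on $u$ only through its parity. These six numbers lie in $(0,\varepsilon)$ and, together with $2\pi$, are linearly independent over the rationals.

For $x=(n,y)$ let $\delta_x\in\Z_{p_0}$ be the difference of the values of the two controls $8n+5$ and $8n+4$ in the row $(0,y)$. For $1\le\nu\le m$ let $\Theta_{\nu,x}$ project onto the configurations with $\delta_x=\nu$ and $\delta_{x'}=0$ for $0<|x'-x|_\infty\leq2r$. The \emph{coupling gates} are
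\[
C_x=\exp\Big(-\ii\varepsilon\sum_{\nu=1}^m\Theta_{\nu,x}\otimes h_{\nu,x}\Big).
\]

All ladder and coupling gates commute with each other. Indeed, they are diagonal on the controls, $P^0S^0=S^0P^0=0$, and $\Theta_{\nu,x}\Theta_{\nu',x'}=0$ whenever $x\ne x'$ and the two moves overlap. Let $v_R$ and $v_C$ be the automorphisms obtained by applying $A\mapsto U^*AU$ for all ladder gates $U$, respectively all coupling gates, and put $v=v_Cv_R=v_Rv_C$.

\paragraph{\textit{The Dynamics:}}
The \emph{step} $n$ is the following operation. First apply $K_{8n-1},K_{8n},\dots,K_{8n+6}$, in this order, in every row. Then apply those ladder and coupling gates for which $n-1$ is the last plane met by their support. With $M=4r+2$, the step acts within the planes $n-M+1,\dots,n$. Its automorphism in the Heisenberg picture is
\begin{equation}\label{w}
w_n=k_nv_n^{-1}v_{n+1}=v_n^{-1}k_nv_{n+1}.
\end{equation}
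Here $k_n$ comes from the duality gates, and $v_n$ from the ladder and coupling gates supported in the planes $\leq n-2$. At time $t$ we perform simultaneously all steps $n\equiv t\pmod M$, which have disjoint supports. Thus
\[
\lambda_t=\prod_{n\equiv t}w_n,\qquad \alpha_0=\mathrm{id},\qquad\alpha_{t+1}=\alpha_t\lambda_t\quad(t\in\Z),\qquad \alpha=\alpha_M .
\]
Our dynamics is $\alpha$. It is a circuit of finite depth, and it commutes with the translations in $\Gamma=M\Z\times\Z^{d-1}$. Regarding $M$ consecutive sites as one, we have a fully translation invariant system.

Every gate lies in the centraliser of a balanced state, so balanced states are stationary. In Example \ref{ex} every gate conserves the charges.

\section{Duality and slanted slices}

Let $\bb$ assign an element of $\Z_{p_c}$ to each row $(c,y)$. The automorphism $g^\bb$ fixes the spins and all $X_i$, and multiplies each $Z_i$ by $\zeta^b$, where $b$ is the value of $\bb$ on its row. It acts separately on each ladder, and it commutes with $v_C$. Let $E$ be the average over the compact group of all $g^\bb$, and $\A^0=E\A$. A state is \emph{symmetric} if it is invariant under all $g^\bb$.

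For finitely supported $\ba$, let $Z^\ba$ be the product over the rows of $Z_0^a$. For a finite interval $I$, let $X^\ba_I$ be the product over the rows of $\prod_{i\in I}X_i^a$. A local operator has \emph{degree} $\ba$ if it lies in $Z^\ba\A^0$. In that case $g^\bb$ multiplies it by $\langle\bb,\ba\rangle=\prod_{\text{rows}}\zeta^{ba}$. Every local operator is a finite sum of operators of definite degree.

The algebra $\A^0$ is generated by the spins and, in each row, by
\[
e_{2i}=X_i,\qquad e_{2i+1}=Z_i^{-1}Z_{i+1}.
\]
We have $e_k^p=1$ and $e_ke_{k+1}=\zeta e_{k+1}e_k$. All other pairs commute, and the ordered monomials are orthonormal for $\tau$. Hence there is an automorphism $\kappa$ of $\A^0$, the Kramers--Wannier duality, which fixes the spins and sends $e_k$ to $e_{k+1}$ in every row. Any state $\tau\otimes\sigma$ is preserved by $\kappa^{\pm1}E$.

Let $\s$ be the translation by $(M,0)$, and put $T=\alpha\s$.

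\begin{lem}\label{slices}
For each $j\in\Z$ there is a unital $*$-homomorphism $\iota_j:\A\to\A$ which coincides with $\alpha_{n+Mj}$ on the plane $n$, for every $n$. With $\jmath_j=\iota_{j+1}v^{-1}$, the following hold.
\begin{enumerate}
\item[(i)] $\iota_{j+1}=\alpha\iota_j$ and $T\iota_j=\iota_j\s$. If $\omega$ is balanced, then $\omega\iota_j=\omega$, and $\iota_j$ maps qudit operators into $\mathcal C(\omega)$.
\item[(ii)] If $j'\geq j$ and $A,B\in\A_\loc$, then $\iota_{j'}(A)$ commutes with $\iota_j(\s^nB)$ for all large $n$.
\item[(iii)] $\jmath_j=\iota_j\kappa$ on $\A^0$.
\item[(iv)] The algebras $\iota_j(\A_\loc)$, $j\in\Z$, generate $\A_\loc$.
\end{enumerate}
\end{lem}

\begin{proof}
The automorphism $\lambda_t$ acts separately on the planes $>t$ and $\le t$. It follows that, for $B$ in a plane $n>t$, the operator
\[
\alpha_t^{-1}\alpha_n(B)=\lambda_t\cdots\lambda_{n-1}(B)
\]
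is supported in the planes $>t$. So $\alpha_n(B)$ commutes with $\alpha_t(A)$ if $A$ lies in a plane $n'\leq t$. The choice $t=n'$ shows that the images of different planes commute, so $\iota_0$ exists, and so does $\iota_j=\alpha^j\iota_0$. The choice $t=n'+M(j'-j)$ gives (ii).

The identities in (i) follow from $\alpha_{t+M}=\alpha\alpha_t$ and $\s\alpha_t=\alpha_t\s$. Let $\lambda_t^>$ be the part of $\lambda_t$ in the planes $>t$. On the planes $n_0,\dots,n_1$ we have $\iota_0=\alpha_{n_0}\lambda^>_{n_0}\cdots\lambda^>_{n_1-1}$, as one sees plane by plane. This automorphism is a product of gates, so it preserves a balanced state and its centraliser. This proves (i).

Next we interpolate between $\iota_0$ and $\iota_1$. Let $\iota^{(n)}$ be equal to $\iota_1$ on the planes $\leq n-M$, to $\alpha_n$ on the planes $n-M,\dots,n$, and to $\iota_0$ on the planes $\geq n$. It is a homomorphism, because $\alpha_n^{-1}\iota_0$ maps the algebra of the planes $>n$ into itself, and similarly $\alpha_n^{-1}\iota_1$ maps that of the planes $<n-M$ into itself. Plane by plane we find $\iota^{(n+1)}=\iota^{(n)}w_n$. By \eqref{w}, the maps $\mu_n=\iota^{(n)}v_n^{-1}$ therefore satisfy
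\[
\mu_{n+1}=\mu_nk_n .
\]
For local $A$ and large $n$ we have $\mu_{-n}(A)=\iota_0(A)$ and $\mu_n(A)=\jmath_0(A)$. By \eqref{K}, for fixed $i$ and large $n$ the map $k_{-n}\cdots k_{n-1}$ sends $X_i$ to $Z_i^{-1}Z_{i+1}$ and $Z_i$ to $X_{-8n-1}\cdots X_i$. Thus it sends $e_k$ to $e_{k+1}$, which proves (iii).

The same relations show that $\mu_0=\iota_0$ on the spins, on the qudits $i\geq0$ and on $Z_{-1}$. They also show that $\mu_0=\jmath_0$ on the qudits $i\leq-2$, and that $\mu_0(X_{-1})=\jmath_0(Z_{-1})$. The algebra generated in (iv) therefore contains $\mu_0(\A_\loc)=\iota^{(0)}(\A_\loc)$, and with it all local operators in the planes $-M,\dots,0$. It is invariant under $\s^{\pm1}=(\alpha^{-1}T)^{\pm1}$, so it is $\A_\loc$.
\end{proof}

Thus one passes from one slice to the next by the duality followed by $v$. For a state $\phi$ we write
\[
\phi^-=\phi v^{-1}
\]
for the corresponding state just after the duality.

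\section{Order and disorder}

From now on \emph{ergodic} means extremal among $\s$-invariant states. Since $\s$ is asymptotically abelian on $\A$ and on $\A^0$, the following facts hold for both algebras \cite[Section 4.3]{BR}. An invariant state is ergodic if and only if the multiples of the cyclic vector $\Omega$ are the only invariant vectors in its GNS representation. Every invariant state is the barycentre of a unique probability measure on the ergodic states.

In particular, an ergodic state of $\A$ restricts to an ergodic state of $\A^0$. In the representation of an ergodic state $\phi$,
\begin{equation}\label{avg}
\frac1N\sum_{n=1}^N\s^{\pm n}A\longrightarrow\phi(A)\quad\text{strongly},
\end{equation}
because these averages converge on $\Omega$ and asymptotically commute with $\A$.

For ergodic $\phi$ let $\mathcal N(\phi)$ be the set of degrees of local operators with non-zero expectation. By \eqref{avg} it is closed under addition, so it is a group. The primes being distinct, it is the direct sum of groups $\mathcal N_c(\phi)$ supported on the rows of colour $c$. Clearly $\phi g^\bb=\phi$ if and only if $\langle\bb,\ba\rangle=1$ for all $\ba\in\mathcal N(\phi)$.

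The \emph{top} of a non-zero $\ba\in\mathcal N_c(\phi)$ is the largest $y$ such that $\ba$ does not vanish on the row $(c,y)$. Let $\Top_c(\phi)$ be the set of all tops. Then $\phi$ is symmetric exactly when all these sets are empty. We call $\phi$ \emph{fully ordered} if they are all equal to $\Z^{d-1}$.

\begin{lem}\label{top}
If $y\notin\Top_c(\phi)$, then $\phi g^\bb=\phi$ for some $\bb$ which is supported on the rows $(c,y')$ with $y'\geq y$ and does not vanish on $(c,y)$.
\end{lem}

\begin{proof}
The unit vector of the row $(c,y)$ is not in the $\Z_{p_c}$-span of $\mathcal N_c(\phi)$ and the unit vectors of the rows $(c,y')$, $y'<y$. Take for $\bb$ a linear functional which separates it from this span.
\end{proof}

\begin{lem}\label{disorder}
Let $\phi,\chi$ be ergodic states with $\chi=\phi\kappa$ on $\A^0$, or with $\chi=\phi\kappa^{-1}$ on $\A^0$. Let $\ba\in\mathcal N(\phi)$.
\begin{enumerate}
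\item[(i)] In a row on which $\ba$ does not vanish, no $Z_i$ belongs to $\mathcal C(\chi)$.
\item[(ii)] $\chi g^\ba=\chi$.
\item[(iii)] If $\phi$ is fully ordered, then $\chi$ is symmetric.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose $\chi=\phi\kappa$ and put $X_{(n)}=X^\ba_{[0,8Mn)}$. In the other case one uses $\kappa^{-1}$ and the interval $(0,8Mn]$. Choose $A=Z^\ba\kappa(F)$, with $F\in\A^0$ local, such that $\phi(A)\neq0$. Then $A^*\s^nA=\kappa(F^*X_{(n)}\s^nF)$, so by \eqref{avg}
\begin{equation}\label{string}
\frac1N\sum_{n=1}^N\chi\big(F^*X_{(n)}\s^nF\big)\longrightarrow|\phi(A)|^2>0 .
\end{equation}

If some $Z_i$ as in (i) were in $\mathcal C(\chi)$, so would be all its translates under $\s$. For large $n$ one of them lies in the string $X_{(n)}$, away from the supports of $F$ and $\s^nF$. Conjugation by it multiplies $F^*X_{(n)}\s^nF$ by a non-trivial root of unity. All but finitely many terms in \eqref{string} would then vanish. This proves (i).

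For (ii), let $S$ implement $\s$ in the representation of $\chi$, and put $\tilde S=X_{(1)}S$. Then $\tilde S^n=X_{(n)}S^n$, and the terms in \eqref{string} are $\langle F\Omega,\tilde S^nF\Omega\rangle$. By the mean ergodic theorem $\tilde S$ has an invariant unit vector $\xi$. If $B$ is local and supported in the planes $<0$, then for large $n$
\[
\tilde S^{-n}B\tilde S^n=\s^{-n}B,\qquad\tilde S^nB\tilde S^{-n}=\s^n(g^{-\ba}B).
\]
Taking expectations in $\xi$ and using \eqref{avg}, we get $\chi(B)=\langle\xi,B\xi\rangle=\chi(g^{-\ba}B)$. By $\s$-invariance the outer terms agree for all local $B$.

Finally let $\phi$ be fully ordered, and suppose that $0\neq\ba'\in\mathcal N_c(\chi)$. Choose $\ba\in\mathcal N_c(\phi)$ whose top is the smallest row in the support of $\ba'$. Then $\langle\ba,\ba'\rangle\neq1$, contrary to (ii).
\end{proof}

\section{The Lie algebra of a ladder}

In this section we show that two symmetries, one on each side of $v_R$, force the targets of a ladder to be tracial. On a chain of qudits $\C^p$, a \emph{layer} is the conjugation by one and the same two-qudit unitary on all pairs $(u,u+1)$ with $u$ of a given parity.

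\begin{lem}\label{layers}
If $p$ is prime, the only state of the chain which is invariant under all layers is the trace.
\end{lem}

\begin{proof}
Let $\chi$ be invariant and $W=\prod_uX_u^{x_u}Z_u^{z_u}\neq1$ a finite product. We must show that $\chi(W)=0$. After a layer made of Fourier transforms and swaps, we may assume that $f(n)=x_{2n}$ is not identically zero. Let $w$ be the diameter of the support of $f$.

Two layers of swaps shift the even and the odd qudits by two places in opposite directions. Conjugating layers by powers of this shift, we see that $\chi$ is invariant when any two-qudit unitary is applied to all pairs $(2n,2n+2k+1)$, for any fixed $k$. We use the controlled-$X$ and controlled-$Z$ gates, with the even qudit as control. Up to a phase, they multiply the part of $W$ on the odd qudits by
\[
\mathsf X_k=\prod_nX_{2n+2k+1}^{f(n)}\qquad\text{and}\qquad\mathsf Z_k=\prod_nZ_{2n+2k+1}^{f(n)}
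\]
respectively. On the even qudits they change only the exponents $z_u$. Fix a large $N$, and let $W_j$ be an image of $W$ whose odd part has been multiplied by $\mathsf X_{jN}\prod_{l=1}^{j-1}\mathsf Z_{lN+w}$. Then $\chi(W_j)=\chi(W)$.

Pass to a subsequence along which the exponents $z_{2n}$ with $f(n)\neq0$ are constant, so that the even parts commute. For $i<j$ the only non-commuting factors of $W_i$ and $W_j$ are then $\mathsf X_{iN}$ and $\mathsf Z_{iN+w}$, which share exactly one qudit. Hence
\[
W_jW_i^*=\zeta'\,W_i^*W_j\qquad(i<j)
\]
with a fixed root of unity $\zeta'\neq1$. Along a further subsequence $W_j\Omega\to\xi$ and $W_j^*\Omega\to\eta$ weakly. Taking expectations, and letting first $j$ and then $i$ tend to infinity, we obtain $\|\eta\|^2=\zeta'\|\xi\|^2$. So $\xi=0$ and $\chi(W)=\langle\Omega,\xi\rangle=0$.
\end{proof}

\begin{prop}\label{rigid}
Consider a ladder leading from a row of colour $c$ to a row of colour $c'$. Let $\ba$ and $\bb$ be supported on rows of colours $c$ and $c'$ respectively. Suppose that the given ladder is the only one with $\ba\neq0$ on its initial row and $\bb\neq0$ on its final row. Let $\chi$ be a state invariant under $g^\ba$, such that $\chi v_R$ or $\chi v_R^{-1}$ is invariant under $g^\bb$. Then all operators on the targets of this ladder belong to $\mathcal C(\chi)$.
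\end{prop}

\begin{proof}
The two cases differ only in the signs of the angles, so we treat the first. Passing to multiples, we may assume that $\ba$ and $\bb$ equal $-1$ on the two rows. Then on our ladder $\mathsf a=g^\ba$ sends $P^k,S^k$ to $P^{k+1},S^{k+1}$, and $g^\bb$ sends $\Pi^l$ to $\Pi^{l+1}$.

The state $\chi$ is invariant under $\mathsf a$ and under $\mathsf b=v_Rg^\bb v_R^{-1}$. Both act ladder by ladder, and on any other ladder at least one of them is trivial. Their commutators therefore act on our ladder only. Let $v_{k,l}$ be the automorphism of this ladder given by the gates \eqref{R} with $P^k,S^k,\Pi^l$ in place of $P^0,S^0,\Pi^0$. On the ladder $\mathsf b^l=v_{0,0}v_{0,l}^{-1}g^{l\bb}$, and so
\begin{equation}\label{comm}
\mathsf a^k\big(\mathsf a^3\mathsf b^l\mathsf a^{-3}\mathsf b^{-l}\big)\mathsf a^{-k}=v_{k+3,0}\,v_{k+3,l}^{-1}\,v_{k,l}\,v_{k,0}^{-1}.
\end{equation}
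Since $p\geq7$, the levels $k,k+1,k+2$ are distinct from $k+3,k+4,k+5$. Hence all the terms occurring in the gates on the right commute. With $F=\Pi^0-\Pi^l$ and $k'=k+3$, the automorphism \eqref{comm} is generated by the commuting operators
\begin{equation}\label{gens}
F_u\otimes(P_u^{k'}-P_u^k),\qquad F_u\otimes(S_u^{k'}-S_u^k),\qquad F_u\otimes(P_u^{k'}P_{u+1}^{k'}-P_u^kP_{u+1}^k),
\end{equation}
with coefficients $\theta_{1,u},\theta_{2,u},\theta_{3,u}$. These operators have integer spectra. By Kronecker's theorem the multiples of our six angles are dense in the six-dimensional torus. So $\chi$ is invariant under the one-parameter group generated by any one of the three families \eqref{gens}, summed over $u$ of either parity.

Fix a parity and divide the ladder into blocks $\{u,u+1\}$, each with two targets and two controls. The unitaries of a block which preserve $\chi$, when applied to all blocks at once, form a compact Lie group. Let $\mathfrak l$ be its complexified Lie algebra. It contains the first two operators in \eqref{gens} at both $u$ and $u+1$, and the third one at $u$. By linearity this holds for all $k,k'$ and all traceless diagonal $F$.

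The differences $P^{k'}-P^k$ span the diagonal part of $\slp$, and the root components of the differences $S^{k'}-S^k$ include all $|k\rangle\langle k\pm1|$. These operators therefore generate $\slp$, and their brackets of length at least two span $[\slp,\slp]=\slp$. For distinct $l,l',l''$ we have
\[
(\Pi^l-\Pi^{l'})(\Pi^l-\Pi^{l''})=\Pi^l=\Pi^l(\Pi^l-\Pi^{l'}).
\]
It follows that $\mathfrak l$ contains $\Pi^l\otimes\slp$ at $u$ and at $u+1$. Summing over $l$, it contains $\slp$ on each of the two targets.

Now take the third operator in \eqref{gens}, with $F=\Pi^l-\Pi^{l'}$. Its bracket with suitable elements of $\Pi^l_u\otimes\slp$ at $u$, and then of $\slp$ at $u+1$, is a non-zero element of $\Pi_u^l\otimes\slp\otimes\slp$. This space is an irreducible $\slp\oplus\slp$-module, so all of it lies in $\mathfrak l$. Summing over $l$ once more, we conclude that $\mathfrak l$ contains all traceless operators on the two targets.

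Thus $\chi$ is invariant under all layers of the chain of targets. For any $B\geq0$ acting off the targets, Lemma \ref{layers} applies to the positive functional $A\mapsto\chi(AB)$. It gives $\chi(AB)=\tau(A)\chi(B)$, as required.
\end{proof}

\section{Entropy balance}

When the duality turns a fully ordered state into a symmetric one, it removes an amount of information of order $\log p$ per row from any long window. The weak gates at the ends of the window cannot replace it. This is the only place where $\varepsilon$ has to be small.

\begin{lem}\label{balance}
There is an $\varepsilon_0>0$ with the following property. Let $\phi,\psi$ be random ergodic states with the same law, this law being invariant under translations in $y$. Suppose that $\psi^-=\phi\kappa$ on $\A^0$ almost surely. Then neither of the following can hold almost surely:
\begin{enumerate}
\item[(a)] $\phi$ is fully ordered and $\psi^-$ is symmetric;
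\item[(b)] $\psi^-$ is fully ordered and $\phi$ is symmetric.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a large multiple $\ell$ of $8$ and a cube $Y\subset\Z^{d-1}$. Terms $o(|Y|)$ refer to $Y\uparrow\Z^{d-1}$ with $\ell$ fixed, and are absent when $d=1$. The window $\W_k$ is the algebra generated by
\begin{itemize}
\item $e_k,\dots,e_{k+2\ell-2}$ and $Z_{\lfloor k/2\rfloor}$ in each row $(c,y)$ with $y\in Y$,
\item the spins at $(n,y)$ with $y\in Y$ and $0\leq n-\lfloor k/16\rfloor<\ell/8$.
\end{itemize}
In each of these rows, $\W_{2i}$ consists of the qudits $i,\dots,i+\ell-1$. Similarly $\W_{2i+1}$ consists of the qudits $i+1,\dots,i+\ell-1$ and the diagonal operators on $i$ and $i+\ell$. The subalgebra $\W_k^0=E\W_k$ is obtained by omitting the generators $Z_{\lfloor k/2\rfloor}$. Note that $\W_{k+16M}=\s\W_k$.

Let $D_k(\chi)$ and $D_k^0(\chi)$ be the relative entropies of a state $\chi$ with respect to the normalised trace on $\W_k$ and on $\W^0_k$. Put $G_k=D_k-D_k^0$. Then $G_k(\chi)$ is the von Neumann entropy of $\chi E$ minus that of $\chi$, both taken on $\W_k$. It vanishes when $\chi$ is symmetric.

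\emph{The effect of $v$.} Apply the gates of $v$ which meet the window one at a time. A gate which belongs to $\W_k$ does not change $D_k$. There are at most $C_0|Y|+o(|Y|)$ others, where $C_0$ depends only on $d$ and $r$. Each of them is within $3\varepsilon$ of the identity, and leaves unchanged the state on the part of the window outside its support. It therefore changes $D_k$ only through the conditional entropy of a subsystem of bounded dimension.

We use the Alicki--Fannes inequality \cite{AF}. If two density matrices on $\C^N\otimes\mathcal K$ are at distance at most $\eta\leq1/2$ in trace norm, their conditional entropies of $\C^N$ given $\mathcal K$ differ by at most $4\eta\log N+2H(\eta)$, where $H$ is the binary entropy. Hence we can fix $\varepsilon_0$, independently of $\ell$ and $Y$, so that
\begin{equation}\label{b1}
|D_k(\psi)-D_k(\psi^-)|\leq\tfrac14|Y|+o(|Y|)
\end{equation}
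uniformly in $\psi$.

\emph{The effect of $\kappa$.} We have $\kappa\W_k^0=\W_{k+1}^0$ unless $16$ divides $k+1$. In that case each of the two algebras is obtained from a common one by adjoining $|Y|$ spins. Adjoining a spin increases the relative entropy by an amount between $0$ and $2\log q$. Thus
\begin{equation}\label{b2}
|D^0_{k+1}(\phi)-D_k^0(\psi^-)|\leq2|Y|\log q\cdot\mathbf 1_{\{16\,|\,k+1\}}.
\end{equation}
Since $\phi$ and $\psi$ have the same law, the sum of $\E[D_{k+1}(\phi)-D_k(\psi)]$ over $0\leq k<16M$ is zero. By \eqref{b1} and \eqref{b2},
\begin{equation}\label{b3}
\Big|\frac1{16M}\sum_{k=0}^{16M-1}\E\big[G_k(\phi)-G_k(\psi^-)\big]\Big|\leq\Big(\frac14+\frac18\log q\Big)|Y|+o(|Y|).
\end{equation}

\emph{The cost of order.} Suppose that (a) or (b) holds, and let $\chi$ be the one of $\phi,\psi^-$ which is fully ordered. Choose $\bb$ uniformly on the rows of the window, and prepare the window in the state $\chi g^\bb$. For fixed $\chi$, the mutual information between $\bb$ and the window is $G_k(\chi)$. Write $b_y$ for the value of $\bb$ on the row $(0,y)$. By monotonicity and the chain rule,
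\begin{equation}\label{chain}
G_k(\chi)\geq\sum_{y\in Y}I\big(b_y:\W_k\,\big|\,b_{y'},\ y'<y\big),
\end{equation}
and all terms are non-negative.

Call $y$ \emph{good} if there is an $A\in\W_k$ whose degree $\ba\in\mathcal N_0(\chi)$ has top $y$, and which satisfies
\[
\chi\big((A-1)^*(A-1)+(A-1)(A-1)^*\big)\leq\eta .
\]
Fix $\vartheta$ such that the numbers $\mathrm{Re}(e^{\ii\vartheta}\zeta^j)$, $j\in\Z_{p_0}$, are distinct. In the state $\chi g^\bb$, the observable $\mathrm{Re}(e^{\ii\vartheta}A)$ has mean square deviation at most $\eta$ from $\mathrm{Re}(e^{\ii\vartheta}\langle\bb,\ba\rangle)$. Measuring it therefore determines $\langle\bb,\ba\rangle$ with error probability $O(\eta)$. Given the $b_{y'}$ with $y'<y$, this determines $b_y$. By Fano's inequality we can fix $\eta$, depending only on $p_0$, so that each good $y$ contributes at least $\frac12\log p_0$ to \eqref{chain}.

Since $0\in\Top_0(\chi)$, the averages \eqref{avg} provide a local operator with the required properties for $y=0$, apart from membership of the window. For some deterministic $L_0$ it can be found in the cube $|x|_\infty\leq L_0$ with probability at least $3/4$. Take $\ell$ large compared with $L_0$ and $M$. As $\chi$ is $\s$-invariant and its law is invariant under translations in $y$, each $y$ at distance more than $L_0$ from the complement of $Y$ is good with probability at least $3/4$. Therefore
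\[
\E\,G_k(\chi)\geq\tfrac38|Y|\log p_0-o(|Y|).
\]
For the other state $G_k=0$. This contradicts \eqref{b3}, because $p_0>q$ and $\log p_0>1$.
\end{proof}

\section{Invariant states on a slice}

\begin{prop}\label{onslice}
If a state $\omega$ is invariant under $\Gamma$ and $\alpha$, then $\bar\phi=\omega\iota_0$ is balanced.
\end{prop}

\begin{proof}
By Lemma \ref{slices}, $\bar\phi$ is $\Gamma$-invariant and equals $\omega\iota_1$. Hence
\begin{equation}\label{fixed}
\bar\phi^-=\omega\jmath_0=\bar\phi\kappa\qquad\text{on }\A^0 .
\end{equation}
Let $\mathfrak m$ be the ergodic decomposition of $\bar\phi$. By uniqueness it is invariant under translations in $y$. Its images under $\phi\mapsto\phi\kappa$ and $\psi\mapsto\psi^-|_{\A^0}$ are ergodic decompositions of the same state \eqref{fixed}, so they coincide. Gluing over this common image, we obtain random ergodic states $\phi,\psi$, each with law $\mathfrak m$, such that $\psi^-=\phi\kappa$ on $\A^0$.

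\emph{Step 1: order spreads along links.} Let $(c,y)\to(c',y+s)$ be either of the links \eqref{links}. We claim that
\begin{equation}\label{spread}
\Top_c(\phi)+s\subset\Top_{c'}(\psi),\qquad\Top_c(\psi^-)+s\subset\Top_{c'}(\phi^-).
\end{equation}
Suppose that $\ba\in\mathcal N_c(\phi)$ has top $y$, but $y+s\notin\Top_{c'}(\psi)$. Put $\chi=\psi^-v_C$. By Lemma \ref{disorder}(ii) the state $\psi^-$ is invariant under $g^\ba$, and hence so is $\chi$. By Lemma \ref{top} the state $\chi v_R=\psi$ is invariant under some $g^\bb$, where the smallest row in the support of $\bb$ is $(c',y+s)$. The ladder from $(c,y)$ to $(c',y+s)$ is then the only one joining the supports of $\ba$ and $\bb$. By Proposition \ref{rigid} the operators on its targets belong to $\mathcal C(\chi)$. They are fixed by $v_C$, so they belong to $\mathcal C(\psi^-)$. This contradicts Lemma \ref{disorder}(i).

For the second inclusion, suppose that $\ba\in\mathcal N_c(\psi^-)$ has top $y$, but $y+s\notin\Top_{c'}(\phi^-)$. In the same way $\phi$ is invariant under $g^\ba$, and $\phi v_R^{-1}=\phi^-v_C$ is invariant under a suitable $g^\bb$. Proposition \ref{rigid}, applied to $\phi$, again contradicts Lemma \ref{disorder}(i).

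\emph{Step 2: there is no order.} The probability that $y\in\Top_c(\phi)$ does not depend on $y$. By \eqref{spread} it does not decrease when $c$ is replaced by $c+1$. As the colours form a cycle, it does not depend on $c$ either. The first inclusion in \eqref{spread} is therefore almost surely an equality:
\[
\Top_{c+1}(\psi)=\Top_c(\phi),\qquad\Top_{c+2}(\psi)=\Top_c(\phi)+s_c .
\]
Eliminating $\psi$ gives $\Top_{c+1}(\phi)=\Top_c(\phi)+s_c$, and eliminating $\phi$ gives $\Top_{c+2}(\psi)=\Top_{c+1}(\psi)+s_c$. So for $\mathfrak m$-almost every state
\[
\Top_{c+2}=\Top_{c+1}+s_{c+1}=\Top_{c+1}+s_c\qquad\text{for all }c .
\]
The sets $\Top_c$ are thus translates of one another, and they are invariant under all the differences $s_{c+1}-s_c$. These differences generate $\Z^{d-1}$. Hence almost surely $\phi$ and $\psi$ are either both symmetric or both fully ordered.

Suppose that the second event has positive probability, and condition on it. Then $\phi$ and $\psi$ still have the same translation invariant law, and $\psi^-$ is symmetric by Lemma \ref{disorder}(iii). This is case (a) of Lemma \ref{balance}, which is impossible.

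The same argument, based on the second inclusion in \eqref{spread}, shows that $\phi^-$ and $\psi^-$ are both symmetric or both fully ordered. The latter is excluded by case (b). We conclude that $\bar\phi$ and $\bar\phi^-$ are symmetric.

\emph{Step 3: identification.} The state $\chi=\bar\phi^-v_C=\bar\phi v_R^{-1}$ is symmetric too. Apply Proposition \ref{rigid} to $\chi$ and to $\bar\phi$, with $\ba$ and $\bb$ supported on single rows. We find that every target operator $A$ lies in $\mathcal C(\chi)$ and in $\mathcal C(\chi v_R)$. So both $A$ and $v_R(A)$ lie in $\mathcal C(\chi)$. For $A=|1\rangle\langle3|$ on the target $u$,
\[
P^2_u\,v_R(A)=\ii\sin\theta_{2,u}\;\Pi^0_u\otimes|2\rangle\langle3| .
\]
Multiplying by matrix units of the target and summing, we get $\Pi_u^0\in\mathcal C(\chi)$. By symmetry all $\Pi^l_u$ lie in $\mathcal C(\chi)$. Thus $\mathcal C(\chi)$ contains all ladder gates, so that $\chi=\bar\phi$, and it contains all $Z_i$. Since $v_C$ fixes the $Z_i$, they also lie in $\mathcal C(\bar\phi^-)$.

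By \eqref{fixed} and symmetry, $\bar\phi^-=\bar\phi\kappa E$. As $\kappa(X_i)=Z_i^{-1}Z_{i+1}\in\mathcal C(\bar\phi)$, we have $X_i\in\mathcal C(\bar\phi^-)$. Therefore $\bar\phi^-=\tau\otimes\sigma$ for some spin state $\sigma$, and $\bar\phi=\bar\phi^-\kappa^{-1}E=\tau\otimes\sigma$. In particular this state is invariant under $v_C$.

Let $B$ be a local spin operator. Let $\Theta$ project onto the configurations with $\delta_x=\nu$ and $\delta_{x'}=0$ at all other sites of a sufficiently large cube. Then $\tau(\Theta)>0$ and
\[
v_C(\Theta\otimes B)=\Theta\otimes e^{\ii\varepsilon h_{\nu,x}}Be^{-\ii\varepsilon h_{\nu,x}} .
\]
So $e^{\ii\varepsilon h_{\nu,x}}$ lies in the centraliser of $\sigma$. Since $\varepsilon\|h_\nu\|<\pi$, the move $h_{\nu,x}$ is a polynomial in this unitary, and the proof is complete.
\end{proof}

\section{Ergodicity}

A single slice does not carry all observables, because some information could travel parallel to the slices. We now show that this does not happen. Let $\B_k$ be the $*$-algebra generated by $\iota_j(\A_\loc)$, $0\leq j\leq k$.

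\begin{prop}\label{extension}
Let $\omega_0$ be a balanced $\s$-invariant state, and let $\omega$ be a $T$-invariant state with $\omega\iota_0=\omega_0$. Then $\omega=\omega_0$ on $\B_k$ for every $k\geq0$.
\end{prop}

\begin{proof}
We first describe $\B_{k+1}$. For finitely supported $\ba$ put $U=\jmath_k(Z^\ba)$. By Lemma \ref{slices}(iii),
\begin{equation}\label{U}
T^nU=(T^{n'}U)\,\iota_k\big(X^\ba_{(8Mn',8Mn]}\big),\qquad n'<n .
\end{equation}
By Lemma \ref{slices}(ii), $T^{n'}U$ commutes with any given element of $\B_k$ when $n'$ is sufficiently negative. Hence $U$ normalises $\B_k$. Moreover $\jmath_k$ maps operators of degree $\ba$ into $U\B_k$. So $\B_{k+1}$ is the sum over $\ba$ of the $T$-invariant spaces $U\B_k=\B_kU$. We call $F\in U\B_k$ a \emph{new} element of $\B_{k+1}$ if $\ba\neq0$. For such $F$ and local $A$, \eqref{U} and Lemma \ref{slices}(ii) give, for all large $n$,
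\begin{equation}\label{exchange}
\iota_0(A)\,T^{-n}F=(T^{-n}F)\,\iota_0(A),\qquad\iota_k(A)\,T^nF=(T^nF)\,\iota_k(g^\ba A).
\end{equation}
We write $F_N^\pm=\frac1N\sum_{n=N+1}^{2N}T^{\pm n}F$.

Note that $\omega_0$ is $T$-invariant and $\omega_0\iota_0=\omega_0$. Let $\mathsf P$ be the projection onto the $T$-invariant vectors in its GNS representation. We prove the following statements together, for all $\omega_0$, by induction on $k$.
\begin{enumerate}
\item[(A$_k$)] The assertion of the proposition holds on $\B_k$.
\item[(B$_k$)] If $\omega_0$ is ergodic, then $\mathsf PB\Omega=\omega_0(B)\Omega$ for $B\in\B_k$.
\item[(C$_k$)] If $k\geq1$, then $\omega_0$ vanishes on the new elements of $\B_k$.
\end{enumerate}
For $k=0$ they follow from Lemma \ref{slices}(i). Assume them for $k$. We claim that
\begin{equation}\label{claim}
\mathsf PF\Omega=0\qquad\text{if $\omega_0$ is ergodic and $F$ is a new element of $\B_{k+1}$.}
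\end{equation}

Let us first see that this completes the induction. The ergodic components $\phi$ of a balanced $\s$-invariant state $\omega_0$ are almost all balanced. Indeed, let $O=[H,A]$, where $A$ is local and $H$ is a move or a local qudit operator. By \eqref{avg}, the mean of $|\phi(O)|^2$ is the Ces\`aro limit of $\omega_0(O\,\s^nO^*)$. For large $n$ this term equals $\omega_0([H,A\,\s^nO^*])=0$. Countably many such $O$ suffice.

By \eqref{claim} and dominated convergence we thus have $\omega_0(F_N^{+*}F_N^+)\to0$ for every $\omega_0$. Since $F_N^{+*}F_N^+\in\B_k$, statement (A$_k$) gives
\[
|\omega(F)|^2=|\omega(F_N^+)|^2\leq\omega_0(F_N^{+*}F_N^+)\longrightarrow0 .
\]
This applies in particular to $\omega=\omega_0$. We obtain (A$_{k+1}$) and (C$_{k+1}$), and (B$_{k+1}$) follows from (B$_k$) and \eqref{claim}.

\emph{Proof of \eqref{claim}.} Suppose that $\xi=\mathsf PF\Omega\ne0$, and scale $F$ so that $\|\xi\|=1$. Then $\langle\xi,F\Omega\rangle=1$, and $F_N^\pm\Omega\to\xi$ in norm. By the invariance of $\xi$, the mean ergodic theorem and (B$_k$),
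\begin{equation}\label{limit}
\lim_N\langle\xi,F_N^-B\Omega\rangle=\langle\xi,F\mathsf PB\Omega\rangle=\omega_0(B),\qquad B\in\B_k .
\end{equation}
For $B\in\iota_0(\A_\loc)$ the left-hand side is $\langle\xi,B\xi\rangle$, by \eqref{exchange}. So (A$_k$) applies to the vector state of $\xi$, and shows that it agrees with $\omega_0$ on $\B_k$.

Let $B\in\iota_0(\A_\loc)$, let $A$ be a local qudit operator, and put $\tilde A=\iota_k(g^\ba A)$. Recall that $\tilde A\in\mathcal C(\omega_0)$. Using \eqref{exchange}, then this fact, and then \eqref{limit}, we get
\begin{align*}
\omega_0\big(B\,\iota_k(A)\big)&=\lim_N\omega_0\big(F_N^{-*}B\,\iota_k(A)F_N^+\big)=\lim_N\omega_0\big(BF_N^{-*}F_N^+\tilde A\big)\\
&=\lim_N\big\langle F_N^-(\tilde AB)^*\Omega,\xi\big\rangle=\omega_0(\tilde AB).
\end{align*}
That is,
\begin{equation}\label{twotime}
\omega_0\big(B\,\iota_k(A)\big)=\omega_0\big(B\,\iota_k(g^\ba A)\big).
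\end{equation}
Choose a row on which $\ba\neq0$. If $k=0$, then \eqref{twotime} fails for $A=Z_0$ in this row and $B=\iota_0(A^*)$.

If $k\geq1$, take a ladder which ends in this row, and let $c$ be the colour of its initial row. For $B\geq0$ with $\omega_0(B)=1$, the formula
\[
\chi(A)=\omega_0\big(B\,\iota_k(v_R^{-1}A)\big)=\omega_0\big(B\,\jmath_{k-1}(v_CA)\big)
\]
defines a state of the ladder. It is positive because $\iota_k$ maps qudit operators into $\mathcal C(\omega_0)$. By (C$_k$) it vanishes on operators of non-zero degree, so it is symmetric. By \eqref{twotime} the state $\chi v_R$ is invariant under $g^{p_c\ba}$, which is trivial on the targets and non-trivial on the controls. Extend $\chi$ to $\A$ by taking its product with the trace. Proposition \ref{rigid} applies, with the two symmetries supported on the two rows of the ladder, and yields
\begin{equation}\label{indep}
\omega_0\big(B\,\jmath_{k-1}(A)\big)=\omega_0(B)\,\tau(A)
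\end{equation}
for all local operators $A$ on the targets, and all $B\geq0$ in $\iota_0(\A_\loc)$ with $\omega_0(B)>0$.

On the other hand, finitely many slices cannot erase so much information. If $A\geq0$ is local, then $EA$ is the average of finitely many positive operators, one of which is $A$. Hence $A\leq C\,EA$, and
\[
\jmath_j(A)\leq C\,\iota_j(\kappa EA)=C\,\jmath_{j-1}(v\kappa EA).
\]
The constant $C$ depends only on the extent of the support of $A$ in the $y$ directions, and $v\kappa E$ increases this extent by a bounded amount. Let $A$ be a rank one projection on $L$ targets of our ladder, and put $\hat A=\jmath_{k-1}(A)$. Iteration gives
\[
\hat A\leq C_kB,\qquad B=\iota_0\big(\kappa E(v\kappa E)^{k-1}A\big)\geq0,
\]
with $C_k$ independent of $L$. The maps $\iota_j$, $v$ and $\kappa E$ preserve $\omega_0$, so $\omega_0(\hat A)=\omega_0(B)=p_c^{-L}$. Also $\hat A=\iota_k(v_R^{-1}A)$ is a projection in $\mathcal C(\omega_0)$. By \eqref{indep},
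\[
p_c^{-L}=\omega_0(\hat A)\leq C_k\,\omega_0(\hat AB\hat A)=C_k\,\omega_0(B\hat A)=C_k\,p_c^{-2L}.
\]
This is false for large $L$, and \eqref{claim} is proved.
\end{proof}

We can now state the main result.

\begin{thm}\label{main}
Let $d\geq1$, let $h_1,\dots,h_m$ be any moves, and let $\alpha$ be the circuit of Section 2 with $0<\varepsilon\leq\varepsilon_0$. A $\Gamma$-invariant state is invariant under $\alpha$ if and only if it is of the form $\tau\otimes\sigma$, where
\[
\sigma([h_{\nu,x},B])=0
\]
for all $\nu$, all $x\in\Z^d$ and all spin operators $B$.
\end{thm}

\begin{proof}
We have seen that balanced states are stationary. Conversely, let $\omega$ be invariant under $\Gamma$ and $\alpha$, and hence under $T$. By Proposition \ref{onslice} the state $\omega_0=\omega\iota_0$ is balanced, and by Proposition \ref{extension} it agrees with $\omega$ on every $\B_k$. By Lemma \ref{slices}(i) and (iv), any local operator is carried into some $\B_k$ by a power of $\alpha$. Both states are $\alpha$-invariant, so $\omega=\omega_0$.
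\end{proof}

\begin{cor}[Boltzmann ergodic hypothesis]\label{boltzmann}
For the moves of Example \ref{ex}, the states invariant under $\Gamma$ and $\alpha$ are exactly the mixtures \eqref{hyp} of the Gibbs states \eqref{gibbs}. In particular, for every $\Gamma$-invariant initial state $\omega$, all weak$^*$ limit points of $\frac1t\sum_{j=0}^{t-1}\omega\alpha^j$ are such mixtures.
\end{cor}

\begin{proof}
Gibbs states are balanced. Conversely, the state $\sigma$ of Theorem \ref{main} is invariant under all swaps of neighbours, and hence under all finite permutations of the sites. By St\o rmer's theorem \cite{St}, any such state is a mixture $\int\varrho^{\otimes\Z^d}\pi(d\varrho)$ of product states. For $H\in\Q'$ and $B\in M_q(\C)$ put $O=[H,B]$. If $x\neq0$, then
\[
\int|\tr(\varrho O)|^2\,\pi(d\varrho)=\sigma(O_0O_x^*)=\sigma([H_0,B_0O_x^*])=0 .
\]
So $\pi$-almost every $\varrho$ lies in $\Q''=\Q$. The last assertion holds because the limit points are invariant under $\Gamma$ and $\alpha$.
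\end{proof}

\section{Local equilibrium}

We remain in the setting of Example \ref{ex}. Since Corollary \ref{boltzmann} assumes nothing about the state, it has consequences which are uniform over all states.

For a finite set $\Lambda$ and an operator $A$ supported in it, let $\mathcal M_\Lambda A$ be the Haar average of $U^*AU$ over the unitaries $U$ in $\Lambda$ which commute with all the charges $\sum_{x\in\Lambda}Q_x$. This is the microcanonical average of $A$, and it lies in the algebra generated by these charges. Let $\Gamma_t$ be the set of $x\in\Gamma$ with $|x|_\infty\leq t$. If $L$ is a large multiple of $M$, our gates also define a unitary $U_L$ on the torus $(\Z/L\Z)^d$.

\begin{prop}
Let $A$ be supported in $\Lambda$, put $A^\circ=A-\mathcal M_\Lambda A$, and denote its translates by $A^\circ_x$. Then
\begin{equation}\label{oneblock}
\lim_{t\to\infty}\Big\|\frac1{t|\Gamma_t|}\sum_{j=0}^{t-1}\sum_{x\in\Gamma_t}\alpha^j(A^\circ_x)\Big\|=0 .
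\end{equation}
Moreover,
\[
\lim_{L\to\infty}\ \sup_\Psi\big|\langle\Psi,A\Psi\rangle-\langle\Psi,(\mathcal M_\Lambda A)\Psi\rangle\big|=0,
\]
where the supremum is over all normalised joint eigenvectors of $U_L$ and the translations in $\Gamma$.
\end{prop}

\begin{proof}
We may assume that $A$ is self-adjoint. The density matrix of $\omega_\varrho$ in $\Lambda$ commutes with the unitaries defining $\mathcal M_\Lambda$, so $\omega_\varrho(A^\circ)=0$. For each $t$ choose a state in which the operator in \eqref{oneblock} has expectation equal in modulus to its norm, and average this state over the same space-time translations. Any weak$^*$ limit point of the averaged states is invariant under $\Gamma$ and $\alpha$. By Corollary \ref{boltzmann} it vanishes on $A^\circ$, which proves \eqref{oneblock}.

For fixed $t$ and large $L$, the operator in \eqref{oneblock} is the same on the torus as on $\Z^d$. Its expectation in $\Psi$ equals $\langle\Psi,A^\circ\Psi\rangle$. Letting first $L$ and then $t$ tend to infinity gives the second statement.
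\end{proof}

\begin{rem}
Thus in any fixed region the reduced density matrix of every such eigenvector is asymptotically a function of the charges in that region. We do not claim that the mixing measure $\pi$ of an eigenvector, or of a time average, is concentrated at one point. That would require control of charge transport on macroscopic scales, and our argument gives no rate of convergence.
\end{rem}

\end{document}
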